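\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\BR{\mathbb{R}}
\newcommand\BC{\mathbb{C}}
\newcommand\dd{{\mathrm d}}
\newcommand\vep{\varepsilon}
\newcommand\Ta{\Theta}
\newcommand\vt{\vartheta}
\newcommand\kp{\kappa}
\newcommand\CO{\mathcal{O}}
\newcommand\CU{\mathcal{U}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Gradient graphs of $C^1$ viscosity solutions of \\ Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

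\begin{abstract}
We prove that a $C^1$ viscosity solution of a Hessian equation still solves the equation, in a geometric sense, on the locus where its Hessian is infinite, provided that it is semiconvex in some variables and semiconcave in the others. For the special Lagrangian equation, in every dimension and for every phase, the gradient graph of such a solution is area-minimizing, and is real analytic outside a set of codimension five. If the solution is $C^{1,\alpha}$ with $\alpha>1/3$, then it is itself real analytic outside a set of codimension five, and hence everywhere in dimensions up to four. The exponent and the codimension are both optimal. For the deformed Hermitian--Yang--Mills/Leung--Yau--Zaslow equation, semiconvex $C^1$ viscosity solutions are Bedford--Taylor solutions. We also give a Sobolev exponent, depending on the dimension and the phase, which forces the gradient graph of a semiconvex solution to be minimal. A variation of quadrics shows that this exponent is sharp for a wide range of phases.
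\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\BR^n$ be a domain and let $F$ be a continuous function on the space $\Sym(n)$ of real symmetric matrices. We consider viscosity solutions of
\begin{align}\label{eq_F}
 F(D^2u)=0 ~.
\end{align}
This means that $u$ is continuous, that $F(D^2\phi(x))\geq0$ whenever a $C^2$ function $\phi$ touches $u$ from above at $x$, and that $F(D^2\phi(x))\leq0$ whenever $\phi$ touches $u$ from below at $x$. For a symmetric or Hermitian matrix $M$ with eigenvalues $\lambda_j$, write $\vt(M)=\sum_j\arctan\lambda_j$. Our main examples are the special Lagrangian equation
\begin{align}\label{eq_SL}
 \vt(D^2u)=\Ta ~,
\end{align}
and its mirror, the deformed Hermitian--Yang--Mills/Leung--Yau--Zaslow (dHYM/LYZ) equation \cite{LYZ} on a domain of $\BC^n$,
\begin{align}\label{eq_LYZ}
 \vt\bigl([u_{j\bar k}]\bigr)=\Ta ~.
\end{align}
The \emph{gradient graph} of $u$ is the set $\Gamma=\{x+iDu(x):x\in X\}\subset\BC^n$. When $u$ is semiconvex but not $C^1$, we replace $Du(x)$ by the subdifferential of $u$ at $x$. A Lipschitz submanifold of $\BC^n$ is \emph{special Lagrangian of phase $\Ta$} if it can be oriented so that $\re(e^{-i\Ta}\dd z_1\wedge\cdots\wedge\dd z_n)$ restricts to its volume form almost everywhere. It is then area-minimizing. The gradient graph of a smooth solution of \eqref{eq_SL} has this property \cite{HL82}.

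Harvey and Lawson \cite{HL09} solved the Dirichlet problem for \eqref{eq_SL} in the viscosity sense, for every phase. When $|\Ta|\geq(n-2)\frac{\pi}{2}$, the solutions are analytic; see \cite{WY14}. In the \emph{subcritical} range $|\Ta|<(n-2)\frac\pi2$, Nadirashvili--Vl\u{a}du\c{t} \cite{NV10} found solutions on domains of $\BR^3$ that are exactly $C^{1,1/3}$, and Wang--Yuan \cite{WY13} found solutions with arbitrarily small H\"older exponent. In these examples the gradient graph passes analytically across the locus where the Hessian blows up. Tsai--Tsui--Wang \cite{TTW} observed a similar continuation for the blow-up solutions of their variation of quadrics ansatz. On the other hand, Mooney--Savin \cite{MS24} constructed a Lipschitz viscosity solution whose gradient graph is not minimal; see also \cite{MSh}. Two questions arise, both of which are discussed in \cite{Fan}.
\begin{itemize}
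\item When is the gradient graph of a viscosity solution special Lagrangian?
\item Is a $C^{1,\alpha}$ solution with $\alpha>1/3$ smooth?
\end{itemize}
Fan \cite{Fan} proved that in dimension three, a semiconvex solution of class $W^{2,1}$ has a smooth area-minimizing gradient graph. Bhattacharya--Orriols--Skorobogatova \cite{BOS} found a singular $C^{1,1}$ solution on $\BR^5$, so that in the second question one must allow a singular set of codimension five.

We answer both questions, in all dimensions, for the following class.

\begin{defn}\label{def_saddle}
A function $u$ is \emph{semi-saddle} if each point has a neighborhood with orthonormal coordinates $x=(x',x'')\in\BR^d\times\BR^{n-d}$, $0\leq d\leq n$, and a constant $K$, such that $u+\frac K2|x'|^2$ is convex in $x'$ and $u-\frac K2|x''|^2$ is concave in $x''$.
\end{defn}

Semiconvex and semiconcave functions are semi-saddle. The class contains the singular solutions of \cite{NV10,WY13,MS24,MSh,BOS}, their negatives, and their sums in separate variables. Our first result holds for every equation.

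\begin{thm}\label{thm_general}
Let $u\in C^1(X)$ be a semi-saddle viscosity solution of \eqref{eq_F}. Then $\Gamma$ is a Lipschitz submanifold. At $\mathcal H^n$-almost every point of $\Gamma$, its tangent plane is a limit of graphs of matrices $N\in\Sym(n)$ with $F(N)=0$.
\end{thm}

The measure here is the area of $\Gamma$, and not Lebesgue measure on $X$. A H\"older continuous gradient can have a Cantor part, in which case a positive portion of $\Gamma$ lies over a null set and has vertical tangent planes. No smooth function touches $u$ from both sides there. The content of the theorem is that the equation holds on this portion as well.

\begin{thm}\label{thm_SL}
Let $u\in C^1(X)$ be a semi-saddle viscosity solution of \eqref{eq_SL}, in any dimension and of any phase.
\begin{enumerate}
\item The gradient graph $\Gamma$ is special Lagrangian of phase $\Ta$. It is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$. The function $u$ is real analytic outside a relatively closed set of Hausdorff dimension at most $n-1$.
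\item If $u\in C^{1,\alpha}_{\mathrm{loc}}(X)$ with $\alpha>1/3$, then $u$ is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$.
\end{enumerate}
When $n\leq4$, the sets of dimension at most $n-5$ are empty.
\end{thm}

The examples of \cite{MS24}, \cite{NV10} and \cite{BOS} show, respectively, that $C^1$ cannot be weakened to Lipschitz, that $1/3$ cannot be lowered, and that $n-5$ cannot be improved. No Sobolev regularity is assumed in Theorem~\ref{thm_SL}, and no $C^{1,\alpha}$ bound with $\alpha<1$ implies the $W^{2,1}$ hypothesis of \cite{Fan}.

Continuation across the singular locus on the mirror side is raised as a question in \cite{TTW}. Theorem~\ref{thm_general} applies to \eqref{eq_LYZ}, and gives the following statement for $C^1$ solutions. Let $\omega=\frac i2\sum_j\dd z_j\wedge\dd\bar z_j$.

\begin{cor}\label{cor_LYZ}
A locally semiconvex $C^1$ viscosity solution of \eqref{eq_LYZ}, of any phase, satisfies
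\[ \im\Bigl(e^{-i\Ta}\bigl(\omega+i\cdot\tfrac i2\partial\bar\partial u\bigr)^n\Bigr)=0 \]
as an identity of Bedford--Taylor measures.
\end{cor}

We next replace $C^1$ by a Sobolev condition. For a subcritical phase, let
\begin{align}\label{eq_kstar}
 k_*=\text{the largest integer strictly less than }~\frac n2+\frac\Ta\pi ~,
\end{align}
so that $1\leq k_*\leq n-2$.

\begin{thm}\label{thm_Sob}
Suppose that $|\Ta|<(n-2)\frac\pi2$.
\begin{enumerate}
\item The gradient graph of a locally semiconvex viscosity solution of \eqref{eq_SL} of class $W^{2,k_*}_{\mathrm{loc}}$ is special Lagrangian. It is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$.
\item Suppose that $k_*<\binom{n-k_*+1}{2}$, which always holds if $n\leq4$ or $\Ta\leq0$. Then there is a semiconvex viscosity solution on a ball whose gradient graph is not minimal, and which belongs to $W^{2,q}$ for all $1\leq q<k_*$.
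\end{enumerate}
\end{thm}

For $n=3$ we have $k_*=1$, and part (1) is Fan's theorem. Part (2) shows that his statement fails in dimension four when $\Ta>0$.

The proof of Theorem~\ref{thm_general} starts from the Legendre transform, in the manner of the rotation arguments of \cite{Yuan02,CSY,MS24}. Continuity of $Du$ becomes strict convexity of a $C^{1,1}$ function $h$. One then needs test functions for $h$ whose Hessians are positive definite and close to a given degenerate value of $D^2h$. We obtain them by averaging $h$ over a small section. The section is chosen by a density theorem that holds for every strictly convex function, with no doubling assumption on its Monge--Amp\`ere measure. The tools for that theorem are classical: the regions of Macbeath \cite{Mac}, as used by Ewald--Larman--Rogers \cite{ELR}, and the centered sections of Caffarelli \cite{Caf}.

We do not remove the semi-saddle hypothesis, so the two questions above are not settled here for arbitrary solutions. We also do not decide whether $k_*$ is sharp when the inequality in Theorem~\ref{thm_Sob}(2) fails.

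Section~\ref{sec_touch} constructs the test functions, and Section~\ref{sec_graph} proves Theorem~\ref{thm_general}. Section~\ref{sec_SL} treats the special Lagrangian equation. Corollary~\ref{cor_LYZ} and the first part of Theorem~\ref{thm_Sob} are proved in Section~\ref{sec_semiconvex}, and the examples are given in Section~\ref{sec_examples}. The density theorem is proved in the appendix.

\section{Test functions for a strictly convex function}\label{sec_touch}

We write $|E|$ for the Lebesgue measure of a set $E$, and use the operator norm for matrices.

\begin{prop}\label{prop_touch}
Let $h$ be a strictly convex $C^{1,1}$ function on an open ball $B\subset\BR^n$. For almost every $\xi_0\in B$, the matrix $D^2h(\xi_0)$ is a limit of \emph{positive definite} matrices, each of which is the Hessian of a quadratic polynomial that touches $h$ from below at some point of $B$.
\end{prop}

\begin{proof}
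Let $|D^2h|\leq L$ almost everywhere. For almost every $\xi_0$, the matrix $A=D^2h(\xi_0)$ lies in the essential range of $D^2h$. Fix such an $A$, and fix $\vep\in(0,1)$. There is a compact set $E\subset B$ of positive measure on which $|D^2h-A|<\vep$.

Choose a ball $B_0\Subset B$ that contains $E$ in its interior. The supremum of the tangent planes of $h$ at points of $B_0$, plus $\operatorname{dist}(\cdot,B_0)^2$, is a convex function of superlinear growth on $\BR^n$ that agrees with $h$ on $B_0$. We apply Lemma~\ref{lem_density} to it. This gives an affine function $\ell$ and a nonempty open convex set $S\Subset B_0$ such that $h<\ell$ in $S$, $h=\ell$ on $\partial S$, and
\begin{align}\label{eq_dense}
 |S\setminus E|\leq\vep^{n+1}|S| ~.
\end{align}
For $\xi$ near $\overline S$, define
\begin{align}\label{eq_average}
 \phi(\xi)=\ell(\xi)+\frac1{|S|}\int_S(h-\ell)\bigl((1-\vep)\xi+\vep\eta\bigr)\,\dd\eta ~.
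\end{align}
The Hessian of $\phi$ is continuous, because it is the convolution of a bounded function with an integrable one. Explicitly, $D^2\phi(\xi)$ is $(1-\vep)^2$ times the average of $D^2h$ over the set $S_\xi=(1-\vep)\xi+\vep S$.

If $\xi\in\overline S$, then $S_\xi\subset S$ and $|S_\xi|=\vep^n|S|$. By \eqref{eq_dense}, $|S_\xi\setminus E|\leq\vep|S_\xi|$. Hence
\begin{align}\label{eq_phi}
 D^2\phi\geq0 \quad\text{and}\quad |D^2\phi-A|\leq(1+4L)\vep \qquad\text{on }\overline S ~.
\end{align}
On $\partial S$ we have $\phi<\ell=h$, since $S_\xi\subset S$. At the minimum point of $h-\ell$ we have $\phi>h$, since the average of $h-\ell$ over an open set exceeds its minimum.

Consequently, for all small $s\in(0,\vep)$, the function $\phi+s|\xi|^2-h$ attains its maximum over $\overline S$ at an interior point $\xi_1$. Then $h$ is touched from below at $\xi_1$ by a quadratic polynomial with Hessian $D^2\phi(\xi_1)+sI$. By \eqref{eq_phi}, this matrix is positive definite and lies within $(2+4L)\vep$ of $A$.
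\end{proof}

\section{Gradient graphs of $C^1$ solutions}\label{sec_graph}

In this section we prove Theorem~\ref{thm_general}. The statement is local, so we work on a product of balls $B=B'\times B''$ on which Definition~\ref{def_saddle} holds with some $K\geq 0$.

\subsection{The Legendre transform}

Set
\[ \kp=K+1 ~,\qquad J=\diag(I_d,-I_{n-d}) ~,\qquad f(x)=u(x)+\tfrac\kp2\,x\cdot Jx ~. \]
Let $x,z\in B$, $\xi=Df(x)$ and $\eta=Df(z)$. Uniform convexity in $x'$ and uniform concavity in $x''$ give
\begin{align*}
 f(z',x'')&\geq f(x)+\xi'\cdot(z'-x')+\tfrac12|x'-z'|^2 ~,\\
 f(x',z'')&\geq f(z)+\eta'\cdot(x'-z')+\tfrac12|x'-z'|^2 ~,\\
 f(x',z'')&\leq f(x)+\xi''\cdot(z''-x'')-\tfrac12|x''-z''|^2 ~,\\
 f(z',x'')&\leq f(z)+\eta''\cdot(x''-z'')-\tfrac12|x''-z''|^2 ~.
\end{align*}
Combining them yields the familiar monotonicity of saddle functions \cite{Roc},
\[ J(\xi-\eta)\cdot(x-z)\geq|x-z|^2 ~. \]
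Thus $Df$ is continuous and injective. By invariance of domain, it is a homeomorphism onto an open set $\CU$, and its inverse $x(\xi)$ is $1$-Lipschitz.

Put $w(\xi)=\xi\cdot x(\xi)-f(x(\xi))$. The chain rule gives $Dw(\xi)=x(\xi)$ almost everywhere. Therefore $w\in C^{1,1}$, and
\begin{align}\label{eq_monotone}
 J(\xi-\eta)\cdot\bigl(Dw(\xi)-Dw(\eta)\bigr)\geq|Dw(\xi)-Dw(\eta)|^2>0 \qquad\text{for }\xi\neq\eta ~.
\end{align}
The strict positivity reflects the differentiability of $u$. By \eqref{eq_monotone}, $w$ is locally convex in $\xi'$ and concave in $\xi''$.

The part of $\Gamma$ over $B$ has the bi-Lipschitz parametrization
\begin{align}\label{eq_param}
 \xi\longmapsto Dw(\xi)+i\bigl(\xi-\kp J\,Dw(\xi)\bigr) ~,\qquad \xi\in\CU ~.
\end{align}
Its tangent plane is almost everywhere $\Pi(D^2w(\xi))$, where
\[ \Pi(M)=\{Mv+i(v-\kp JMv):v\in\BR^n\} ~. \]
The plane $\Pi(M)$ depends continuously on $M\in\Sym(n)$. If $M$ is invertible, it is the graph of $M^{-1}-\kp J$.

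Let $M'$ and $M''$ denote the diagonal blocks of $M$, and put
\[ \CO=\{M\in\Sym(n): M'>0,\ M''<0\} ~. \]
This set is open and convex. Taking a Schur complement shows that $\det M$ has the sign $(-1)^{n-d}$ on $\CO$. In particular, all matrices in $\CO$ are invertible.

\subsection{Transferring test functions}

\begin{lem}\label{lem_transfer}
If a quadratic polynomial $q$ with Hessian $M\in\CO$ touches $w$ from below at $\xi_1\in\CU$, then $F(M^{-1}-\kp J)\geq0$.
\end{lem}

\begin{proof}
Let $x_1=Dw(\xi_1)=Dq(\xi_1)$. For $x$ near $x_1$, let $\xi=Df(x)$, and let $\eta$ be the solution of $Dq(\eta)=x$. Both points are near $\xi_1$. The function $q^*(x)=x\cdot\eta-q(\eta)$ is a quadratic polynomial with Hessian $M^{-1}$.

The function $\zeta''\mapsto x\cdot(\xi',\zeta'')-w(\xi',\zeta'')$ is convex and is critical at $\xi''$. The function $\zeta'\mapsto x\cdot(\zeta',\eta'')-q(\zeta',\eta'')$ is concave and is critical at $\eta'$. Hence
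\begin{align*}
 f(x)=x\cdot\xi-w(\xi)&\leq x\cdot(\xi',\eta'')-w(\xi',\eta'')\\
 &\leq x\cdot(\xi',\eta'')-q(\xi',\eta'')\leq q^*(x) ~,
\end{align*}
with equality at $x_1$. So $q^*-\frac\kp2x\cdot Jx$ touches $u$ from above at $x_1$.
\end{proof}

The following proposition implies Theorem~\ref{thm_general}, in view of \eqref{eq_param}.

\begin{prop}\label{prop_main}
For almost every $\xi\in\CU$, the matrix $D^2w(\xi)$ is a limit of matrices $M\in\CO$ with $F(M^{-1}-\kp J)=0$.
\end{prop}

\begin{proof}
Consider $h=w+|\xi''|^2$. For $\xi\neq\eta$, write $a=\xi-\eta$ and $b=Dw(\xi)-Dw(\eta)$. By \eqref{eq_monotone},
\[ a\cdot\bigl(Dh(\xi)-Dh(\eta)\bigr)=Ja\cdot b+2a''\cdot b''+2|a''|^2\geq|b|^2-2|a''||b|+2|a''|^2\geq\tfrac12|b|^2>0 ~. \]
Thus $h$ is strictly convex on every ball in $\CU$, and Proposition~\ref{prop_touch} applies.

For almost every $\xi$, with $A=D^2w(\xi)$, and for every $\vep>0$, we obtain a quadratic polynomial touching $w$ from below whose Hessian $M$ satisfies $M'>0$ and $|M-A|<\vep$. Since $A''\leq0$, the matrix $M_+=M-\diag(0,\vep I)$ belongs to $\CO$. It is also the Hessian of a quadratic polynomial touching $w$ from below. By Lemma~\ref{lem_transfer},
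\[ F(M_+^{-1}-\kp J)\geq0 ~,\qquad |M_+-A|<2\vep ~. \]
Now apply the same argument to $-u$, with $x'$ and $x''$ exchanged and with $F(N)$ replaced by $-F(-N)$. The Legendre transform becomes $-w(-\,\cdot\,)$. For almost every $\xi$ we obtain $M_-\in\CO$ with
\[ F(M_-^{-1}-\kp J)\leq0 ~,\qquad |M_--A|<2\vep ~. \]
The segment from $M_-$ to $M_+$ lies in $\CO$. The intermediate value theorem gives a point $M$ on it with $F(M^{-1}-\kp J)=0$, and $|M-A|<2\vep$.
\end{proof}

\begin{rmk}
For a general $F$, some structural hypothesis on $u$ is needed. Every $C^1$ function of $x_1$ alone is a viscosity solution on $\BR^3$ of $\lambda_2(D^2u)=0$, where $\lambda_2$ is the middle eigenvalue. Its gradient graph need not be rectifiable.
\end{rmk}

\section{The special Lagrangian equation}\label{sec_SL}

We use the following published result. For a constant phase, the dimension bound is due to Dimler \cite{Dim}.

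\begin{thm}[{\cite[Theorem 1.1]{BOS}}]\label{thm_BOS}
Let $v$ be a $C^{1,1}_{\mathrm{loc}}$ function on an open subset of $\BR^n$ such that $\vt(D^2v)$ is almost everywhere equal to a constant. Then $v$ is smooth outside a relatively closed set of Hausdorff dimension at most $n-5$. This set is empty if $n\leq4$.
\end{thm}

Where it is smooth, $v$ solves an analytic elliptic equation, and is therefore real analytic.

\subsection{Minimality}

\begin{lem}\label{lem_calibrated}
Let $w\in C^{1,1}_{\mathrm{loc}}(\CU)$. Suppose that $D^2w$ is almost everywhere a limit of matrices $M\in\CO$ with $\vt(M^{-1}-\kp J)=\Ta$. Then the image of \eqref{eq_param} is special Lagrangian of phase $\Ta$. Moreover, $w$ is real analytic outside a relatively closed set $\Sigma\subset\CU$ of Hausdorff dimension at most $n-5$.
\end{lem}

\begin{proof}
The pullback of $\dd z_1\wedge\cdots\wedge\dd z_n$ under \eqref{eq_param} is $\Delta(D^2w)\,\dd\xi$, where
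\[ \Delta(M)=\det\bigl(M+i(I-\kp JM)\bigr) ~. \]
Since $\Pi(M)$ is Lagrangian, $|\Delta(D^2w)|$ is the area element. For $M\in\CO$,
\[ \Delta(M)=\det M\cdot\det\bigl(I+i(M^{-1}-\kp J)\bigr) ~. \]
Passing to the limit, we find $(-1)^{n-d}e^{-i\Ta}\Delta(D^2w)=|\Delta(D^2w)|$ almost everywhere. This proves the first claim.

Let $\sigma\in(0,\frac\pi2)$ satisfy $\cot\sigma=\kp$, and introduce the unitary coordinates
\[ \tilde x+i\tilde y=(e^{-i\sigma}z',e^{i\sigma}z'') ~. \]
Along \eqref{eq_param}, we have $\tilde x=\sin\sigma\,J\xi$ and $\tilde y=\cos\sigma\,\xi-J\,Dw(\xi)/\sin\sigma$. The submanifold is therefore the gradient graph of the $C^{1,1}_{\mathrm{loc}}$ function
\[ v(\tilde x)=\tfrac\kp2\,\tilde x\cdot J\tilde x-w\bigl(J\tilde x/\sin\sigma\bigr) ~. \]
In these coordinates, $\Pi(M)$ is the graph of $\kp J-(1+\kp^2)JMJ$.

A unitary map shifts the Lagrangian angle of every plane by the same amount, modulo $\pi$. So the continuous function
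\[ M\longmapsto\vt\bigl(\kp J-(1+\kp^2)JMJ\bigr)-\vt(M^{-1}-\kp J) \]
is constant modulo $\pi$ on the connected set $\CO$, and hence is constant. It follows that $\vt(D^2v)$ is almost everywhere constant, and Theorem~\ref{thm_BOS} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_SL}(1)]
Proposition~\ref{prop_main} and Lemma~\ref{lem_calibrated} give the assertions about $\Gamma$ locally. The local orientations agree on overlaps, since each is determined by the calibration.

The set $\CU\setminus\Sigma$ is connected, because $\CU$ is connected and $\mathcal H^{n-1}(\Sigma)=0$. The analytic function $\det D^2w$ does not vanish identically on it, by the area formula and the equality $Dw(\CU)=B$. Its zero set therefore has dimension at most $n-1$. Off this zero set and $\Sigma$, the inverse function theorem shows that $Df=(Dw)^{-1}$ is analytic at the corresponding point of $B$. Finally, the Lipschitz homeomorphism $Dw$ preserves closed sets and does not increase Hausdorff dimension.
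\end{proof}

\subsection{The exponent $1/3$}

\begin{proof}[Proof of Theorem~\ref{thm_SL}(2)]
By the last paragraph, it suffices to show that $A=D^2w(\xi_0)$ is invertible for every $\xi_0\in\CU\setminus\Sigma$. Differentiating \eqref{eq_monotone} gives
\begin{align}\label{eq_coercive}
 Jv\cdot Av\geq|Av|^2 \qquad\text{for all } v\in\BR^n ~.
\end{align}
Suppose that $Ae=0$ for some $e\neq0$. Write $e=e'+e''$, with $e'\in\BR^d\times0$ and $e''\in0\times\BR^{n-d}$. By the symmetry of $A$ and by \eqref{eq_coercive},
\[ 0=Je\cdot Ae=e'\cdot Ae'-e''\cdot Ae''\geq|Ae'|^2+|Ae''|^2 ~. \]
We may thus assume that $e$ is a unit vector in one of the two factors. The second derivative $w_{ee}$ then has a fixed sign and vanishes at $\xi_0$. Hence $Dw_{ee}(\xi_0)=0$.

The points $x_t=Dw(\xi_0+te)$ consequently satisfy $|x_t-x_0|\leq C|t|^3$. Since $f\in C^{1,\alpha}_{\mathrm{loc}}$,
\[ |t|=|Df(x_t)-Df(x_0)|\leq C|t|^{3\alpha} ~. \]
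This is impossible for small $t\neq0$ when $\alpha>1/3$.
\end{proof}

In low dimensions we obtain a characterization.

\begin{cor}
Let $n\leq4$. A locally semiconvex viscosity solution of \eqref{eq_SL} is $C^1$ if and only if its gradient graph is a real analytic submanifold.
\end{cor}

\begin{proof}
One direction is Theorem~\ref{thm_SL}(1). If $u$ is not $C^1$, then some subdifferential contains a segment. The vertical line through this segment meets $\Gamma$ in a compact interval of positive length. If $\Gamma$ were analytic at an endpoint of the interval, it would contain a neighborhood of that endpoint in the line.
\end{proof}

\section{Semiconvex solutions}\label{sec_semiconvex}

In this section $u$ is semiconvex, but is not assumed to be $C^1$. We take $d=n$ and $J=I$. Fix a ball $B\Subset X$. Extend $u+\frac K2|x|^2$ from $B$ to a convex Lipschitz function on $\BR^n$, and add $\frac12|x|^2$. The result is a function $f$ that agrees with $u+\frac\kp2|x|^2$ on $B$.

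Let $w=f^*$ be its Legendre transform. Then $0\leq D^2w\leq I$. The part of $\Gamma$ over $B$ is parametrized by \eqref{eq_param} on $\CU=(Dw)^{-1}(B)$. When $u$ is $C^1$, this agrees with the construction of Section~\ref{sec_graph}.

\subsection{Sums of minors}

Let $P$ be a linear combination of minors, including the constant $1$. By Jacobi's formula for the minors of an inverse matrix,
\[ \widetilde P(M)=\det M\cdot P(M^{-1}-\kp I) \]
extends to a linear combination of minors of $M$. Let $u_\vep$ denote the standard mollifications of $u$.

\begin{lem}\label{lem_minors}
For every $\varphi\in C_c(B)$,
\[ \lim_{\vep\to0}\int\varphi\,P(D^2u_\vep)\,\dd x=\int\varphi(Dw)\,\widetilde P(D^2w)\,\dd\xi ~. \]
\end{lem}

\begin{proof}
Let $f_\vep$ be the mollification of $f$, and let $w_\vep=f_\vep^*$. For small $\vep$, the substitution $x=Dw_\vep(\xi)$ turns the integral on the left into $\int\varphi(Dw_\vep)\widetilde P(D^2w_\vep)\,\dd\xi$.

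We have $0<D^2w_\vep\leq I$, and $w_\vep\to w$ uniformly, hence also in $C^1_{\mathrm{loc}}$. The functions $\varphi(Dw_\vep)$ are supported in a fixed bounded set and converge uniformly. The lemma follows from the weak continuity of minors under weak-$*$ convergence in $W^{2,\infty}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_LYZ}]
Here the real dimension is $2n$. For smooth $u$, the form in the statement is the pullback, under the real gradient map $x\mapsto(x,Du)$, of a form with constant coefficients. It therefore equals $P(D^2u)\,\dd x$, where $P$ is a linear combination of minors.

The polynomial $P$ vanishes on every matrix satisfying \eqref{eq_LYZ}. By Proposition~\ref{prop_main}, $\widetilde P(D^2w)=0$ almost everywhere on $\CU$. By Lemma~\ref{lem_minors}, $P(D^2u_\vep)\,\dd x$ converges weakly to zero.

On the other hand, $u+K|x|^2$ is continuous and plurisubharmonic. The wedge products formed from $u_\vep$ thus converge to the Bedford--Taylor products formed from $u$ \cite{BT}.
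\end{proof}

\subsection{The Sobolev exponent}

\begin{proof}[Proof of Theorem~\ref{thm_Sob}(1)]
Let $w$ be twice differentiable at $\xi_0\in\CU$. Put $A=D^2w(\xi_0)$, $x_0=Dw(\xi_0)$ and $M=A+\vep I$. Inserting $\xi=\xi_0+M^{-1}(x-x_0)$ into the inequality $f(x)\geq x\cdot\xi-w(\xi)$ shows that a quadratic polynomial with Hessian $M^{-1}$ touches $f$ from below at $x_0$. Hence $\vt(M^{-1}-\kp I)\leq\Ta$.

Let $j=\dim\ker A$, and let $\vep\to0$. Each of the $j$ zero eigenvalues contributes $\frac\pi2$ to the limit of the phase, and each other eigenvalue contributes more than $-\frac\pi2$. So $j<n$ and $j\frac\pi2-(n-j)\frac\pi2<\Ta$. By \eqref{eq_kstar}, $j\leq k_*$. Writing $\sigma_l$ for the $l$-th elementary symmetric function of the eigenvalues, we conclude that
\begin{align}\label{eq_rank}
 \sigma_{n-k_*}(D^2w)>0 \qquad\text{almost everywhere on }\CU ~.
\end{align}

Apply Lemma~\ref{lem_minors} with $P(N)=\sigma_{k_*}(N+\kp I)$, for which $\widetilde P=\sigma_{n-k_*}$. Since $u\in W^{2,k_*}_{\mathrm{loc}}$, we get
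\[ \int\varphi\,\sigma_{k_*}(D^2f)\,\dd x=\int\varphi(Dw)\,\sigma_{n-k_*}(D^2w)\,\dd\xi ~. \]
Together with \eqref{eq_rank}, this shows that the preimage under $Dw$ of a null subset of $B$ is null.

By Alexandrov's theorem, for almost every $\xi\in\CU$, the function $f$ is therefore twice differentiable at $x=Dw(\xi)$, and $w$ is twice differentiable at $\xi$. At such points $D^2w(\xi)=(D^2f(x))^{-1}\in\CO$, and \eqref{eq_SL} holds classically. Lemma~\ref{lem_calibrated} completes the proof.
\end{proof}

\section{Non-minimal solutions from a variation of quadrics}\label{sec_examples}

We now prove Theorem~\ref{thm_Sob}(2). We let the coefficients of a quadric vary over a base of dimension $k_*$; compare \cite{TTW}, where the base is an interval. The use of the Cauchy--Kovalevskaya theorem follows \cite{NV10,WY13}, and the idea of attaching a solution to a vertical piece is that of \cite{MS24}. Our examples are local, whereas the singular set in \cite{MS24} is compact.

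Write
\[ k=k_* ~,\qquad m=n-k ~,\qquad c=k\tfrac\pi2-\Ta ~. \]
The inequality $k<\frac n2+\frac\Ta\pi$ gives $c<m\frac\pi2$. Since the phase is subcritical, $k\geq\frac n2+\frac\Ta\pi-1>\frac{2\Ta}\pi$, which gives $c>0$.

\subsection{The partial Legendre transform}

Let $W(p,z)$ be a $C^2$ function of $(p,z)\in\BR^k\times\BR^m$ with $W_{pp}>0$. Define $u(t,z)=p\cdot t-W(p,z)$, where $t=W_p(p,z)$. Then
\[ u_{tt}=W_{pp}^{-1} ~,\qquad u_{tz}=-W_{pp}^{-1}W_{pz} ~,\qquad u_{zz}=W_{zp}W_{pp}^{-1}W_{pz}-W_{zz} ~. \]
The gradient graph of $u$ is obtained from that of $-W$ by multiplying the first $k$ complex coordinates by $i$. It follows that
\begin{align}\label{eq_partial}
 \vt(D^2u)=k\tfrac\pi2-\vt(D^2W) ~.
\end{align}
Indeed, this identity holds modulo $\pi$ on the convex set of matrices with $W_{pp}>0$, and it holds exactly at $D^2W=\diag(I_k,0)$.

\subsection{The construction}

Since $k<\binom{m+1}2$, there are traceless matrices $A_1,\ldots,A_k\in\Sym(m)$ with $\tr(A_iA_j)=\delta_{ij}$. For $b>0$, set
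\begin{align}\label{eq_ansatz}
 W_0(p,z)=\tfrac12\,z\cdot\Bigl(bI+\sum_{j=1}^kp_jA_j\Bigr)z ~,\qquad \rho(p,z)=c-\vt(D^2W_0) ~.
\end{align}
At $z=0$ we have $D^2W_0=\diag(0,\,bI+\sum_jp_jA_j)$, and so
\[ \rho(p,0)=c-m\arctan b+\frac{b}{(1+b^2)^2}|p|^2+O(|p|^3) ~. \]
Fix $b$ slightly larger than $\tan(c/m)>0$. On a small closed ball centered at $p=0$, the function $\rho(\cdot,0)$ then has positive definite Hessian, is negative at the center, and is positive on the boundary. We consider only $p$ in this ball, and only small $z$. The zero set $\{\rho=0\}$ is a real analytic hypersurface, on which $\rho_p\neq0$ and $\vt(D^2W_0)=c$.

The equation $\vt(D^2W)=c$ is elliptic. By the Cauchy--Kovalevskaya theorem, it has an analytic solution near the compact set $\{\rho=0,\ z=0\}$ that agrees with $W_0$ to second order on $\{\rho=0\}$. Write this solution as $W_0+\rho^3\psi$. Expanding the equation to first order in $\rho$ gives
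\[ 6\,\psi\;D\rho\cdot\bigl(I+(D^2W_0)^2\bigr)^{-1}D\rho=1 \qquad\text{on }\{\rho=0\} ~. \]
Thus $\psi>0$ near this hypersurface. Moreover,
\[ (\rho^3\psi)_{pp}=6\rho\psi\,\rho_p\otimes\rho_p+3\rho^2\bigl(\psi\rho_{pp}+\rho_p\otimes\psi_p+\psi_p\otimes\rho_p\bigr)+O(\rho^3) ~. \]
For small $\rho>0$, the cross terms are absorbed by the two positive terms. Hence, for some constant $C$,
\begin{align}\label{eq_est}
 (\rho^3\psi)_{pp}\geq C^{-1}\rho^2I \qquad\text{and}\qquad 0<|(\rho^3\psi)_p|\leq C\rho^2 ~.
\end{align}

Choose a small $\rho_0>0$, and let $Q=\{p:\rho(p,0)\leq\rho_0\}$. For $p\in Q$ and small $z$, define
\[ W=W_0+\max(\rho,0)^3\,\psi ~,\qquad u(t,z)=\max_{p\in Q}\bigl(p\cdot t-W(p,z)\bigr) ~. \]
The function $W$ is $C^2$, and it is convex in $p$ because $W_0$ is affine in $p$. It satisfies
\begin{align}\label{eq_phaseW}
 \vt(D^2W)=c-\min(\rho,0)\geq c ~.
\end{align}
The function $u$ is semiconvex, being a maximum of functions with uniformly bounded Hessians. At $(t,z)=(0,0)$, all maximizers lie in the interior of $Q$. We restrict $u$ to a small ball on which this remains true.

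\subsection{Verification}

Let $s_j(z)=\frac12z\cdot A_jz$, and let $Z=\{t=s(z)\}$. This is a submanifold of codimension $k$. The maximizers are the solutions of
\[ t-s(z)=\bigl(\max(\rho,0)^3\psi\bigr)_p ~. \]

Off $Z$, the maximizer has $\rho>0$, and it is unique by \eqref{eq_est}. By \eqref{eq_partial} and \eqref{eq_phaseW}, $u$ is an analytic solution of \eqref{eq_SL} there. On $Z$, every $p$ with $\rho(p,z)\leq0$ is a maximizer. So $u$ is not differentiable on $Z$, and no $C^2$ function touches it from above there. Thus $u$ is a viscosity subsolution.

Replacing $W$ by $W+\frac\delta2|p|^2$, with $\delta>0$ small, gives $C^2$ functions $u^\delta$ that converge uniformly to $u$ as $\delta\to0$. By \eqref{eq_partial} and \eqref{eq_phaseW}, they satisfy $\vt(D^2u^\delta)\leq\Ta$. Thus $u$ is also a viscosity supersolution.

By \eqref{eq_est}, we have $|D^2u|\leq C\rho^{-2}\leq C|t-s(z)|^{-1}$ off $Z$. If $k\geq2$, then $Z$ has codimension at least two and $Du$ is bounded, so $u\in W^{2,q}$ for all $1\leq q<k$.

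Finally, $\Gamma$ contains the analytic Lagrangian submanifold
\[ \bigl\{\bigl(s(z)+ip,\ z-i(W_0)_z\bigr):\rho(p,z)<0\bigr\} ~. \]
Its Lagrangian angle is $k\frac\pi2-\vt(D^2W_0)=\Ta+\rho$, which is not locally constant. Its mean curvature therefore does not vanish \cite{HL82}. This completes the proof of Theorem~\ref{thm_Sob}.

\appendix
\section{A density theorem for sections}

\begin{lem}\label{lem_density}
Let $h:\BR^n\to\BR$ be convex with superlinear growth. Let $E$ be a compact set of positive measure, and suppose that $h$ is strictly convex in a neighborhood of $E$. For every $\delta\in(0,1)$, there is an affine function $\ell$ such that $S=\{h<\ell\}$ is nonempty, lies in the $\delta$-neighborhood of $E$, and satisfies $|S\setminus E|\leq\delta|S|$.
\end{lem}

\begin{proof}
Fix $t>0$, which will later tend to zero. For $\eta\in\BR^n$, define the Macbeath region
\[ R(\eta)=\{v:h(\eta+v)+h(\eta-v)-2h(\eta)<t\} ~. \]
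It is a bounded, open, symmetric convex set.

\underline{Step 1}: centered sections. Let $\xi\in E$. The function
\[ p\longmapsto\int\max\bigl(h(\xi)+t+p\cdot(\eta-\xi)-h(\eta),\,0\bigr)\,\dd\eta \]
is $C^1$ and tends to infinity with $|p|$. Let $p$ be a minimizer, and put
\[ g(\eta)=h(\xi)+t+p\cdot(\eta-\xi)-h(\eta) ~,\qquad S(\xi)=\{g>0\} ~. \]
The function $g$ is concave, and $g(\xi)=t$. The vanishing of the gradient at $p$ says that $\xi$ is the centroid of $S(\xi)$. The convex set $T=S(\xi)-\xi$ therefore satisfies $-T\subset nT$.

For $v\in T$, the point $\xi$ is the convex combination of $\xi+v$ and $\xi-v/n$ with weights $\frac1{n+1}$ and $\frac n{n+1}$. Both points lie in $S(\xi)$. Hence
\begin{align}\label{eq_gmax}
 g\leq(n+1)t \qquad\text{on }\BR^n ~.
\end{align}

\underline{Step 2}: comparison with Macbeath regions. Choose $\tau\in(0,1)$ with $1-(1-\tau)^n<\delta/2$, and put
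\[ S_\tau(\xi)=\xi+(1-\tau)T ~,\qquad \Lambda=\frac{2n(n+1)}\tau ~,\qquad \lambda=\frac\tau{n+3} ~. \]
We claim that for every $\eta\in S_\tau(\xi)$,
\begin{align}\label{eq_compare}
 T\subset\Lambda R(\eta) \qquad\text{and}\qquad |R(\eta)|\leq\lambda^{-n}|S(\xi)| ~.
\end{align}
By concavity, $g(\eta)\geq\tau t$ and $\eta+\tau T\subset S(\xi)$.

If $v\in\frac\tau nT$, then $\eta\pm v\in S(\xi)$. By \eqref{eq_gmax},
\[ h(\eta+v)+h(\eta-v)-2h(\eta)=2g(\eta)-g(\eta+v)-g(\eta-v)<2(n+1)t ~. \]
The left side is convex in $v$ and vanishes at $v=0$. So $v\in2(n+1)R(\eta)$, which proves the inclusion in \eqref{eq_compare}.

If $v\in R(\eta)$, then $g(\eta+v)>2g(\eta)-t-g(\eta-v)\geq-(n+2)t$. By concavity,
\[ g(\eta+\lambda v)>(1-\lambda)\tau t-\lambda(n+2)t\geq0 ~. \]
Thus $\eta+\lambda R(\eta)\subset S(\xi)$, which proves the volume bound in \eqref{eq_compare}.

\underline{Step 3}: averaging. By strict convexity and the compactness of $E$, the diameters of the sets $R(\xi)$, $\xi\in E$, tend to zero uniformly as $t\to0$. Apply \eqref{eq_compare} with $\eta=\xi$. It shows that every $S(\xi)$ lies in the $r$-neighborhood $E_r$ of $E$, where $r\to0$ as $t\to0$.

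If $\eta\in S_\tau(\xi)$, then $\eta-\xi\in T\subset\Lambda R(\eta)$. Using \eqref{eq_compare} again, we obtain
\[ \frac{|S_\tau(\xi)\setminus E|}{|S(\xi)|}\leq\beta(\xi):=\lambda^{-n}\int_{E_r\setminus E}\frac{\mathbf 1_{\Lambda R(\eta)}(\eta-\xi)}{|R(\eta)|}\,\dd\eta ~. \]
By Fubini's theorem,
\[ \int_E\beta(\xi)\,\dd\xi\leq(\Lambda/\lambda)^n\,|E_r\setminus E| ~. \]
The right side tends to zero with $t$, since $E$ is compact and $\Lambda,\lambda$ do not depend on $t$. For small $t$ we thus have $r<\delta$, and $\beta(\xi)<\delta/2$ for some $\xi\in E$. Since $|S(\xi)\setminus S_\tau(\xi)|<\frac\delta2|S(\xi)|$, the section $S=S(\xi)$ has the required properties.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E.~Bedford and B.~A.~Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{BOS} A.~Bhattacharya, G.~Orriols, and A.~Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, preprint (2026), arXiv:2608.27324.

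\bibitem{Caf} L.~A.~Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. \textbf{45} (1992), 1141--1151.

\bibitem{CSY} J.~Chen, R.~Shankar, and Y.~Yuan, \emph{Regularity for convex viscosity solutions of special Lagrangian equation}, Comm. Pure Appl. Math. \textbf{76} (2023), 4075--4086.

\bibitem{Dim} B.~Dimler, \emph{Partial regularity for Lipschitz solutions to the minimal surface system}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

\bibitem{ELR} G.~Ewald, D.~G.~Larman, and C.~A.~Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika \textbf{17} (1970), 1--20.

\bibitem{Fan} Z.~Fan, \emph{Geometric regularity for semi-convex viscosity solutions to the special Lagrangian equation}, preprint (2026), arXiv:2609.07458.

\bibitem{HL82} R.~Harvey and H.~B.~Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

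\bibitem{HL09} F.~R.~Harvey and H.~B.~Lawson, Jr., \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. \textbf{62} (2009), 396--443.

\bibitem{LYZ} N.~C.~Leung, S.-T.~Yau, and E.~Zaslow, \emph{From special Lagrangian to Hermitian-Yang-Mills via Fourier-Mukai transform}, Adv. Theor. Math. Phys. \textbf{4} (2000), 1319--1341.

\bibitem{Mac} A.~M.~Macbeath, \emph{A theorem on non-homogeneous lattices}, Ann. of Math. (2) \textbf{56} (1952), 269--293.

\bibitem{MS24} C.~Mooney and O.~Savin, \emph{Non $C^1$ solutions to the special Lagrangian equation}, Duke Math. J. \textbf{173} (2024), 2929--2945.

\bibitem{MSh} C.~Mooney and R.~Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, preprint (2025).

\bibitem{NV10} N.~Nadirashvili and S.~Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010), 1179--1188.

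\bibitem{Roc} R.~T.~Rockafellar, \emph{Monotone operators associated with saddle-functions and minimax problems}, Proc. Sympos. Pure Math., vol.~18, Part 1, Amer. Math. Soc., 1970, pp.~241--250.

\bibitem{TTW} C.-J.~Tsai, M.-P.~Tsui, and M.-T.~Wang, \emph{An ansatz for constructing explicit solutions of Hessian equations}, arXiv preprint (2025).

\bibitem{WY13} D.~Wang and Y.~Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. \textbf{135} (2013), 1157--1177.

\bibitem{WY14} D.~Wang and Y.~Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. \textbf{136} (2014), 481--499.

\bibitem{Yuan02} Y.~Yuan, \emph{A Bernstein problem for special Lagrangian equations}, Invent. Math. \textbf{150} (2002), 117--125.

\end{thebibliography}
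\end{document}
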